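\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\Sph}{\mathbb{S}^2\times\mathbb{S}^1}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title{Pseudo-Anosov Flows with Non-Orientable Foliations\\ and Flows on $\Sph$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the transitive pseudo-Anosov flows with non-orientable foliations on closed oriented $3$-manifolds, up to the removal of finitely many periodic orbits. The numbers of half-leaves at the singular orbits give a complete invariant, and every class contains a suspension flow on $\Sph$. In particular, all transitive Anosov flows with non-orientable foliations form a single class. They have Birkhoff sections of genus zero and of genus one, which answers Fried's question for these flows.
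\end{abstract}

\section{Introduction}

Lyapunov graphs record how the basic sets of a flow are assembled. The graphs of Smale flows were determined on $\mathbb{S}^3$ by Franks \cite{Fra} and de Rezende \cite{dR}, and on $\Sph$ by Yu \cite{Yu} and by de Rezende, Ledesma and Manzoli Neto \cite{dRLM}. In these theorems a basic set enters only through its abstract dynamics, and the arrangement of its stable and unstable leaves is forgotten.

The complementary problem is to classify a transitive piece when this arrangement is kept and the ambient manifold may change by surgery on periodic orbits. It is sharpest for transitive Anosov and pseudo-Anosov flows, whose Lyapunov graph is a single vertex. We solve it for all such flows with non-orientable foliations. It turns out that every one of them comes from $\Sph$.

\begin{definition}
Two flows on oriented $3$-manifolds are \textbf{almost equivalent} if, after finitely many periodic orbits are removed from each, there is an orientation preserving homeomorphism that takes oriented orbits to oriented orbits.
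\end{definition}

\begin{definition}
A pseudo-Anosov flow $\phi$ is \textbf{twisted} if its stable line field is non-orientable on the complement of the singular orbits. For a periodic orbit $\gamma$, let $k(\gamma)$ be the number of components of $W^s_{loc}(\gamma)-\gamma$. We denote by $\cK(\phi)$ the list, with multiplicities, of the values $k(\gamma)\geq 3$.
\end{definition}

Anosov flows are the pseudo-Anosov flows without singular orbits. A regular orbit has $k=2$ or $k=1$, according to whether its multipliers are positive or negative, so $\cK(\phi)$ is finite. Any flow having an orbit with an odd number of prongs is twisted. Our main result is the following.

\begin{theorem}\label{main}
Let $\phi_1$ and $\phi_2$ be twisted transitive pseudo-Anosov flows on closed oriented $3$-manifolds.
\begin{enumerate}
\item $\phi_1$ and $\phi_2$ are almost equivalent if and only if $\cK(\phi_1)=\cK(\phi_2)$.
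\item Each of them is almost equivalent to a flow on $\Sph$, namely the suspension of a pseudo-Anosov homeomorphism of the sphere, with one-pronged singularities allowed.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
On closed oriented $3$-manifolds:
\begin{enumerate}
\item every twisted transitive Anosov flow is almost equivalent to the suspension of the toral automorphism $-\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and so has a Birkhoff section of genus one;
\item a transitive pseudo-Anosov flow has a Birkhoff section of genus zero if and only if it is twisted.
\end{enumerate}
\end{corollary}

Fried \cite{Fr3} proved that transitive Anosov flows have Birkhoff sections and asked whether the genus can always be taken to be one. His question does not assume that the foliations are orientable; see the history in \cite{Ts2}. Later work has concentrated on the orientable case, known as the Christy--Fried--Ghys conjecture. Minakawa, and Dehornoy and Shannon \cite{DS}, showed that orientable Anosov suspensions are all almost equivalent. Tsang treated return maps of Penner type \cite{Ts2} and flows on graph manifolds \cite{Ts3}. Barthelm\'e, Salmoiraghi and Tsang \cite{BST} proved uniqueness in the orientable case when one more operation is allowed. We know of no earlier classification of twisted flows or of flows with singular orbits. Our method depends on one-pronged singularities, and we make no claim about orientable foliations.

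The proof has two main steps. A pseudo-Anosov return map defines a loop in a stratum of quadratic differentials. We first show that its almost equivalence class depends only on this loop modulo Dehn twists in cylinders and half twists of pairs of poles. We then change the section so as to create many poles. In such a stratum the twists and half twists account for the whole fundamental group, except for its action on prongs.

Section~\ref{sec2} contains background material. Section~\ref{sec3} describes two changes of cross section, and Section~\ref{sec4} deals with Dehn twists. Sections~\ref{sec5} and~\ref{sec6} carry out the two steps above. Theorem~\ref{main} is proved in Section~\ref{sec7}; sufficiency follows from Propositions~\ref{loops}, \ref{unique} and~\ref{moves}.

\section{Background and Definitions}\label{sec2}

\subsection{Flat Surfaces and Pseudo-Anosov Maps}

A \textbf{flat surface} is a closed connected oriented surface $\Sigma$ with a finite nonempty set $Z$ of marked points and an atlas on $\Sigma-Z$ with transition maps $(x,y)\mapsto\pm(x,y)+\mathrm{const}$. Each $z\in Z$ is a cone point of angle $m(z)\pi$, with $m(z)\geq1$. The $m(z)$ horizontal rays at $z$ are its \textbf{prongs}, and $z$ is a \textbf{pole} if $m(z)=1$. If $g$ is the genus, then
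\begin{equation}\label{GB}
\sum_{z\in Z}(m(z)-2)=4g-4.
\end{equation}
All isotopies fix $Z$.

A \textbf{pseudo-Anosov map} is a homeomorphism $f$ of a flat surface that preserves $Z$ and has derivative $\pm\mathrm{diag}(\lambda^{-1},\lambda)$, with $\lambda>1$. We write $f\sim f'$ when the suspension flows are almost equivalent. Marking or unmarking an orbit of two-pronged points does not change the class of $f$. For a periodic orbit of $f$, the number $k$ is the number of cycles in which $f$ permutes its prongs.

We use the standard properties of these maps \cite{FLP}. The horizontal and vertical foliations are minimal and uniquely ergodic. Periodic points are dense, and heteroclinic cycles of regular orbits are shadowed by periodic orbits. Isotopic pseudo-Anosov maps are conjugate.

\begin{theorem}[Fried \cite{Fr3}, Brunella \cite{Br}]\label{birkhoff}
A transitive pseudo-Anosov flow on a closed oriented $3$-manifold has a Birkhoff section, and is therefore almost equivalent to the suspension of a pseudo-Anosov map.
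\end{theorem}

We call $f$ twisted if its suspension is twisted. This is automatic if there is a pole.

\begin{lemma}\label{negative}
A twisted pseudo-Anosov map has an unmarked periodic orbit with negative multipliers.
\end{lemma}
\begin{proof}
Remove the marked orbits from the suspension. The double cover that orients the stable direction is connected and is again the suspension of a pseudo-Anosov map, so it has a dense orbit. Take an orbit segment running from near a point to near its image under the deck transformation, project it, and close it up.
\end{proof}

\subsection{Cross Sections}

Let $M_f$ be the mapping torus of $f$, with each marked orbit blown up to a boundary torus. Let $\Omega_0\in H^1(M_f;\mathbb Z)$ be the class of the fiber. A class is \textbf{positive} for a flow if there are $\epsilon,C>0$ such that its integral over every orbit segment of duration $t$ is at least $\epsilon t-C$.

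\begin{theorem}[Fried \cite{Fr1,Fr2}, Thurston \cite{Th}]\label{cone}
Let $F$ be a piecewise linear homeomorphism isotopic to a pseudo-Anosov map $f$, and let $\Omega\in H^1(M_f;\mathbb Z)$ be positive for the suspension flow of $F$. Then $\Omega$ is dual to a cross section of the suspension flow of $f$. The return map to a component of this section, with boundary circles collapsed to marked points, is a pseudo-Anosov map $f_\Omega\sim f$ whose foliations are induced by those of the flow.
\end{theorem}

Indeed, the classes positive for $F$ form a convex set of fibered classes containing $\Omega_0$. They thus lie in the fibered cone of $\Omega_0$, which is the cone of sections of the flow of $f$.

On a boundary torus, the prongs sweep out $k$ parallel closed orbits. Their class $\ell$ is the \textbf{degeneracy curve}. Complete it to a basis $(\mu,\ell)$. The section dual to $\Omega$ has
\begin{equation}\label{count}
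d=\gcd(\Omega(\mu),\Omega(\ell))\ \text{boundary circles on this torus, each with}\ k\,\Omega(\ell)/d\ \text{prongs.}
\end{equation}

We obtain positive classes as follows. Let $R$ be a union of polygonal regions with marked vertices, whose oriented boundary is a sum of terms $e-f^q(e)$ with $q>0$. Place $R$ slightly above the fiber. For each term, attach the \textbf{ribbon} swept out by $e$ during time $q$. The result is a relative $2$-cycle, and we write $\rho$ for its dual class. Generic orbits miss the ribbons and cross $R$ positively. Hence $\Omega_0+N\rho$ is positive for all $N\geq0$.

\section{Changing the Cross Section}\label{sec3}

The first construction uses the pair of pants of Fried \cite{Fr3}.

\begin{lemma}\label{normal}
A twisted pseudo-Anosov map is almost equivalent to one of genus at least two that has a pole and fixes every marked point other than the poles.
\end{lemma}
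\begin{proof}
Let $z_1$ be a marked point. Mark a new periodic orbit passing near $z_1$, and choose a point $z_2$ on it so that $z_1$ and $z_2$ are opposite corners of a small rectangle containing no other marked point. Let $\ell_i$ be the degeneracy curve of the orbit of $z_i$, and put $q_i=j_i\,\Omega_0(\ell_i)$ with $j_i$ large.

In the quadrant of $z_i$ containing the rectangle, $f^{q_i}$ is the linear map $\mathrm{diag}(\lambda^{-q_i},\lambda^{q_i})$ centered at $z_i$. Solving two linear equations gives points $u_1,u_2$ of the rectangle, near its other two corners, with
$$f^{q_1}[z_1,u_1]=[z_1,u_2],\qquad f^{q_2}[z_2,u_2]=[z_2,u_1].$$
Their orbit follows a heteroclinic cycle once and has period $q_1+q_2$. Mark it. Let $\rho$ be the class of the quadrilateral $z_1u_1z_2u_2$, and let $\Omega=\Omega_0+\rho$.

On the torus of $z_i$ the cycle has boundary $\pm j_i\ell_i$. So $\rho(\ell_i)=0$ and $\rho(\mu_i)=\pm j_i$, with signs independent of $j_1,j_2$. On the torus of $u_1$ its boundary runs once along the orbit, so $\Omega$ takes the value $\pm1$ on the meridian. Hence the section is connected, and this torus gives a fixed point with at least $q_1+q_2$ prongs. On the other tori $\rho$ vanishes.

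Take $j_2$ divisible by $\Omega_0(\ell_2)$. By (\ref{count}), the orbit of $z_2$ remains two-pronged and can be unmarked. By the choice of $j_1$ we can give $\Omega(\mu_1)$ any residue modulo $\Omega(\ell_1)$. Residue $1$ turns the orbit of $z_1$ into a fixed point. If $k=1$, residue $0$ turns it into an orbit of poles.

Apply the second choice to the orbit given by Lemma~\ref{negative}, and the first to each remaining marked orbit that does not consist of poles. By (\ref{GB}), the genus is large when the $j_i$ are large.
\end{proof}

We say that a fixed marked point has \textbf{type} $(m,r)$ if it has $m$ prongs and $f$ moves each prong $r$ places counterclockwise. Here $r$ is defined modulo $m$, and $k=\gcd(m,r)$.

\begin{definition}
Let $z$ have type $(m,r)$, with $1\leq r\leq m$. A \textbf{bigon} at $z$ is an embedded subsurface $R$ with oriented boundary $e-f(e)$, where $e$ is a segment from $z$ to an unmarked fixed point $u$. We require that $R$ contain $r$ prongs of $z$ and no prong of $u$, and that all its marked points other than $z$ be interior poles.
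\end{definition}

\begin{lemma}\label{bigon}
Let $R$ be a bigon at $z$, and let $N\geq1$.
\begin{enumerate}
\item There is $f'\sim f$ for which $z$ has type $(m+Nr,r)$ and the genus has increased by $N$ times the genus of $R$. Apart from $z$ and the poles, the marked points and the action on their prongs are unchanged.
\item If $z$ is a pole and $R$ is a disk containing one other pole, then $f\sigma^j$ is isotopic to a pseudo-Anosov map almost equivalent to $f$. Here $\sigma$ is the half twist of the two poles in a neighborhood of $R$, and $j$ is a universal odd integer.
\end{enumerate}
\end{lemma}
\begin{proof}
Mark $u$ and take $\Omega=\Omega_0+N\rho$. The section is obtained by tilting the ribbons and resolving their intersections with the fiber, which lie along $f(e)$. Thus it is the old surface cut along $f(e)$, with a row of copies $R_1,\dots,R_N$ of $R$ inserted next to $R$. The return map is
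$$R\longrightarrow R_1\longrightarrow\dots\longrightarrow R_N\longrightarrow f(R)$$
on these pieces, and is $f$ elsewhere. Each copy adds $r$ prongs at $z$ and none at $u$, which we unmark. This proves (1).

For (2) take $N=1$. Now $z$ becomes two-pronged, and we unmark it too. Let $\pi_1$ be the map from the new surface to the old one that collapses $R_1$ onto $f(e)$, along arcs joining corresponding points of its two sides. Let $\pi_0$ collapse $R$ onto $e$ in the same way and identify $R_1$ with $R$. Then $\pi_1f'=f\pi_0$.

The collapsed poles land at a point of $e$ and at its image on $f(e)$. Slide them simultaneously along these edges to $z$. The maps $\pi_0,\pi_1$ then define isotopy classes of homeomorphisms of marked surfaces, and $f'$ is conjugate to $f\pi_0\pi_1^{-1}$. The class $\pi_0\pi_1^{-1}$ is supported in a disk around $R$ and exchanges its two poles. So it is an odd power of $\sigma$, determined by this local picture alone.
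\end{proof}

Part (2) is a folded version of Minakawa's operation on the torus; see \cite{DS}.

\section{Dehn Twists and Almost Equivalence}\label{sec4}

A simple closed polygon $c\subset\Sigma-Z$ is \textbf{increasing} if $x$ and $y$ both increase strictly along it, in charts continued along $c$. Let $T_c$ be the Dehn twist that moves the left side of $c$ forward relative to its right side. The goal of this section is the following result.

\begin{proposition}\label{twist}
Let $f$ be a twisted pseudo-Anosov map with dilatation $\lambda$. Let $c$ be an increasing polygon in which the ratio of any two slopes is less than $\lambda$. Then for every $j\geq0$ the map $T_c^jf$ is isotopic to a pseudo-Anosov map almost equivalent to $f$.
\end{proposition}

The mirror statement, for negative slopes, follows by reversing the orientation. This is a version of Tsang's theorem on horizontal Goodman surgery \cite{Ts1}. That theorem does not allow poles, so we give a proof. We borrow from it the idea of making $c$ parallel to a periodic orbit by surgeries at its vertices.

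\subsection{Positive Maps}

Let $\mathcal L$ be the local system on $\Sigma-Z$ given by the signs of the transition maps. A \textbf{form} is a $1$-form with coefficients in $\mathcal L$ that is constant on the triangles of some triangulation. Closed forms have classes in the finite dimensional space $H^1(\Sigma,Z;\mathcal L)$.

A \textbf{frame} is a pair of forms with $\alpha\wedge\beta>0$ on every triangle. If both are closed, they are the forms $dx,dy$ of a flat structure $[\alpha,\beta]$. The cone angles are constant along a path of closed frames. The classes of $\alpha$ and $\beta$ are local coordinates on the space of flat structures with given cone angles, up to isotopy; these are the period coordinates \cite{MS}.

The \textbf{positive cone} of a frame consists of the forms $a\alpha+b\beta$, and its \textbf{negative cone} of the forms $a\alpha-b\beta$, where $a,b$ are positive piecewise constant functions. The classes of the closed forms in them make up open convex cones $K^+$ and $K^-$. Closed forms $\xi$ in the negative cone and $\eta$ in the positive cone give a flat structure $[\xi,\eta]$. By convexity, its isotopy class depends only on the classes of $\xi$ and $\eta$.

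We only use frames that are closed near $Z$ and for which these structures have no cone points outside $Z$. A \textbf{sector} at a marked point is a quadrant on which $\alpha$ and $\beta$ have the same sign. Sectors correspond to prongs.

An orientation preserving piecewise linear homeomorphism $F$ of framed marked surfaces is \textbf{positive} if, for some identification of the local systems, $F^*\alpha'$ and $F^*\beta'$ are pointwise nonnegative combinations of $\alpha$ and $\beta$. Then $F^*$ maps $K^+$ into $K^+$, $F_*$ maps $K^-$ into $K^-$, and $F$ maps sectors into sectors. Unless we say otherwise, a flat surface carries the frame $(dx,dy)$.

\begin{lemma}\label{criterion}
Let $F$ be a positive self-map of a frame. Suppose that $F^*\eta=\nu\eta$ and $F_*\xi=\nu'\xi$ for classes $\eta\in K^+$, $\xi\in K^-$, with $\nu>1$ and $\nu'>0$. Then $F$ is isotopic to a pseudo-Anosov map of $[\xi,\eta]$ with dilatation $\nu$. Its action on prongs and its degeneracy curves are obtained by following the sectors under $F$.
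\end{lemma}
\begin{proof}
Represent $\xi$ and $\eta$ by forms in the two cones. Consider the path of frames given by the linear interpolations
$$(\xi,\eta)\longrightarrow(\xi/\nu',\nu\eta)\longrightarrow(\xi/\nu',F^*\eta)\longrightarrow(F^*\xi,F^*\eta).$$
On the last leg the first form stays in the negative cone of $F^*(\alpha,\beta)$, and the second is in its positive cone. The last two legs have constant periods. Hence $F^*[\xi,\eta]$ is isotopic to $[\xi/\nu',\nu\eta]$, and comparing areas gives $\nu'=\nu$. Along the whole path, each vertical ray at a marked point stays in one sector of $F^*(\alpha,\beta)$. This gives the last assertion.
\end{proof}

Let $A\subset\Sigma-Z$ be an annulus made of vertical translates of an increasing polygon $c$. Let $s_A$ be the slope of these translates. We call $A$ \textbf{steady} for $f$ if $s_A(f^na)\leq\lambda^{2n}s_A(a)$ whenever $n\geq1$ and both sides are defined.

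\begin{lemma}\label{steady}
If $A$ is steady and $j\geq1$, then $T_c^jf$ is isotopic to a pseudo-Anosov map with the same cone angles and degeneracy curves as $f$.
\end{lemma}
\begin{proof}
Let $v\in[0,\delta]$ be the vertical offset in $A$, so that $dv=dy-s_A\,dx$. Represent $T_c^j$ by the shear $T(x,v)=(x+\kappa v,v)$ on $A$, where $\kappa>0$. Let $s(a)$ be the least of the numbers $\max s_A$ and $\lambda^{2n}s_A(f^{-n}a)$, over all $n\geq0$ with $f^{-n}a\in A$. This function is piecewise constant, equals $s_A$ on $A$, and satisfies $s\circ f\leq\lambda^2s$. Put
$$\alpha=dy+\kappa^{-1}dx,\qquad\beta=dy-s\,dx.$$
The inequality shows that $f$ is positive for this frame. So is $T$: on $A$ we have $T^*\beta=\beta=dv$, and $T^*\alpha$ is a positive multiple of $dv+t\,dx$ with $0<t<\kappa^{-1}$. Also $dy\in K^+$ and $dx\in K^-$.

Let $\omega=j\,dv/\delta$ on $A$, extended by zero. In cohomology, $T^*\theta=\theta+\theta(c)\omega$. For $n\geq1$ put
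$$i_n=(f^{*n}\omega)(c)=-(f_*^n\omega)(c)\geq0.$$
By unique ergodicity, $\lambda^{-n}f^{*n}\omega$ and $-\lambda^{-n}f_*^n\omega$ converge in cohomology to positive multiples of $dy$ and $dx$. In particular $i_n/\lambda^n$ has a positive limit, so there is $\nu>\lambda$ with $\sum_{n\geq1}\nu^{-n}i_n=1$. The classes
$$\eta=\sum_{n\geq1}\nu^{-n}f^{*n}\omega,\qquad\xi=-\sum_{n\geq0}\nu^{-n}f_*^n\omega$$
then satisfy $(Tf)^*\eta=\nu\eta$ and $(Tf)_*\xi=\nu\xi$. All terms of the two series lie in the closures of $K^+$ and $K^-$ respectively, and the terms with $n$ large lie in the open cones. So Lemma~\ref{criterion} applies. Finally, $Tf=f$ near $Z$.
\end{proof}

\subsection{A Chain of Rectangles}

\begin{lemma}\label{chain}
Under the hypotheses of Proposition~\ref{twist}, $c$ is isotopic to the union of the diagonals of a cyclic chain of rectangles $Q_i\subset\Sigma-Z$ with the following properties.
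\begin{enumerate}
\item The lower left corner $O_i$ of $Q_i$ is the upper right corner of $Q_{i-1}$. The rectangles are otherwise disjoint.
\item The $O_i$ lie on distinct periodic orbits, of periods $p_i$, with positive multipliers.
\item Let $H_i$ and $V_i$ be the unions of the horizontal sides, and of the vertical sides, that meet at $O_i$. If $n\geq1$ is not a multiple of $p_i$, then $f^n(H_i)$ and $f^{-n}(V_i)$ are disjoint from the chain.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be the orbit given by Lemma~\ref{negative}. After a small vertical translation of $c$, there is a thin annulus $A_0$, made of vertical segments centered on $c$, that misses $P$.

\textbf{Step 1: a staircase.} Take vertical segments through the points of $P$ whose union $V$ satisfies $f^{-1}(V)\subset V$ and whose endpoints are forward asymptotic to $P$. Replace $V$ by a high forward iterate. Then $V\cap A_0$ consists of complete vertical segments of $A_0$. By unique ergodicity they are almost equidistributed along $c$ with respect to $dx$.

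Along each edge of $c$, move horizontally and rise by a fixed amount at every segment of $V$. Choose this amount so as to arrive at the next vertex of $c$. We obtain a closed staircase in $A_0$, with horizontal steps $h_i$ whose interiors miss $V$ and vertical steps $v_i\subset V$. The lengths of the $v_i$ are almost proportional to the slopes of the corresponding edges. Hence
\begin{equation}\label{steps}
|v_j|<\lambda|v_i|\quad\text{for all }i,j.
\end{equation}

\textbf{Step 2: arranging that $f^{-n}(v_j)\cap h_i=\emptyset$ for all $n\geq1$.} At present these sets can meet only when $f^{-n}(v_j)$ contains an endpoint of a vertical step $v$. By (\ref{steps}), the midpoint of $f^{-n}(v_j)$ is then below that of $v$ if it contains the lower endpoint, and above if it contains the upper one.

Move each vertical step horizontally by $\epsilon/y$, where $\epsilon>0$ is small and $y$ is the coordinate of its midpoint, measured along $V$ from the point of $P$. This rule is independent of the sign of the chart and commutes with $f$. Since $\epsilon/y$ decreases along each half-leaf, $f^{-n}(v_j)$ moves to the right of $v$ in the first case and to the left in the second. In both cases it now misses the horizontal step concerned. For bounded $n$, this disjointness survives small changes in the heights of the $h_i$, of a size independent of $\epsilon$.

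Move each $v_j$ by a further $o(\epsilon)$, onto the vertical leaf of a new periodic orbit $P(v_j)$. We take it so far along that leaf that it is disjoint from its own iterates. Beyond a bounded $n$, the segments $f^{-n}(v_j)$ stay near $P$, hence outside $A_0$, until $\epsilon\lambda^n$ reaches a fixed small size. The later iterates have total length $O(\epsilon)$. So the heights at which $h_i$ would meet their closure form a closed set of measure $O(\epsilon)$. We move each $h_i$ to a height outside this set, far along the horizontal leaf of a new periodic orbit $P(h_i)$. To allow for this move, the excluded heights are computed with slightly lengthened $v_j$.

All the orbits $P$, $P(h_i)$, $P(v_j)$ are chosen distinct. Therefore the closures of $\bigcup_{n\geq1}f^n(h_i)$ and $\bigcup_{n\geq1}f^{-n}(v_j)$ miss the whole staircase.

\textbf{Step 3: periodic corners.} A corner $h\cap v$ is heteroclinic from $P(v)$ to $P(h)$. Complete it to a cycle by heteroclinic orbits from $P(h)$ to $P$ and from $P$ to $P(v)$. These two orbits miss the staircase, because of their limit sets. Shadowing the cycle gives periodic points arbitrarily near the corner, whose other iterates stay a definite distance from the staircase.

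The quadrant of the corner in which such a point lies is determined by the half-leaves used at $P(h)$ and $P(v)$, if we make an even number of turns about these two orbits. We may choose the half-leaves freely. One more turn about $P$ changes the sign of the multipliers.

So we can replace each upper left corner by a periodic point to its lower right, and each lower right corner by one to its upper left, all with positive multipliers. Consecutive points span thin rectangles satisfying (1) and (2). Property (3) follows from Step 2 for bounded $n$. For larger $n$ it holds because $f^n(H_i)$ and $f^{-n}(V_i)$ are very short and contain an iterate of $O_i$ other than $O_i$.
\end{proof}

\subsection{Proof of Proposition~\ref{twist}}

Assume $j\geq1$, and replace $c$ by the diagonal polygon of the chain.

\textbf{Step 1: two more orbits.} Let $d_i$ and $d_i'$ be the width and height of $Q_i$. Let $q_i=n_ip_i$ with $n_i$ large. Put $u_i=O_i+(d_i+\epsilon_i,-\epsilon_i')$, where the small positive numbers $\epsilon_i,\epsilon_i'$ solve the cyclic system
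$$\epsilon_{i-1}=\lambda^{-q_i}(d_i+\epsilon_i),\qquad\epsilon_i'=\lambda^{-q_i}(d_{i-1}'+\epsilon_{i-1}').$$
Thus $u_i$ is near the lower right corner of $Q_i$. In the same way, with exponents $q_i'=p_iq_i$, we find points $u_i'$ near the upper left corners. They satisfy
$$f^{q_i}[O_i,u_i]=[O_i,u_{i-1}],\qquad f^{q_i'}[O_i,u_{i-1}']=[O_i,u_i'].$$

For $0<n<q_i$, the segment $f^n[O_i,u_i]$ lies close to $f^n(H_i)$ or to $f^{n-q_i}(V_i)$. If $p_i$ does not divide $n$, it therefore misses a fixed neighborhood of the chain. Otherwise it lies in the lower right quadrant of $O_i$, strictly between $[O_i,u_i]$ and $[O_i,u_{i-1}]$. The symmetric statement holds for the $u_i'$. Mark the orbits of the $O_i$, the orbit of the $u_i$ and the orbit of the $u_i'$.

\textbf{Step 2: the twisted map.} By Lemma~\ref{chain}(3), a component of $f^n(Q_i)\cap Q_l$, with $n\geq1$, is either a corner common to consecutive rectangles, or a full crossing in which $f^n(Q_i)$ is the taller and narrower of the two. In a crossing its diagonal is the steeper one. At a common corner the two rectangles lie on opposite sides of a vertical line.

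Hence, for small $\delta$, the vertical translates of $c$ by amounts in $[\delta,2\delta]$ form a steady annulus $A$ without marked points. Let $T$ be the $j$-fold twist in $A$. By Lemma~\ref{steady}, $Tf$ is isotopic to a pseudo-Anosov map $f'$ with the same cone angles and degeneracy curves. It remains to show that $f'\sim f$.

\textbf{Step 3: an annulus and a class.} Let $B$ be the union of the ribbons of the edges $[O_i,u_i]$ with the annular region of the fiber between the polygon $\dots u_{i-1}O_iu_i\dots$ and the upper boundary of $A$. By Step 1 the ribbons meet this region only along their ends. They are also disjoint from each other, since an intersection could be flowed back to the initial edge of one of them.

So $B$ is an embedded planar surface in $M_f$. Its boundary consists of the upper boundary of $A$, one curve on the torus of the $u_i$, and the curve
$$s_i=\mu_i-n_i\ell_i$$
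on the torus of each $O_i$. Here $\mu_i$ is the counterclockwise meridian.

Let $\rho$ be the class of the union of the quadrilaterals $O_iu_iO_{i+1}u_i'$, and let $\Omega=\Omega_0+\rho$. On the torus of $O_i$ this cycle has boundary $\mu_i-(n_i+q_i)\ell_i$, and $\rho(\ell_i)=1$. Therefore $\rho(\mu_i)=n_i+q_i$, and
$$\Omega(s_i)=(n_i+q_i)-n_i(p_i+1)=0.$$
The meridian $\mu_i$ crosses the ribbons exactly $n_i+q_i$ times, so each counterclockwise crossing is positive. The annulus $A$ meets the ribbons only in the upper left quadrants of the $O_i$. It follows that a path running backward along a translate of $c$ in $A$ has only positive intersections with the cycle.

\textbf{Step 4: comparison.} Let $W$ and $W'$ be obtained from $M_f$ and $M_{Tf}$ by Dehn filling along the curves $s_i$. In $W$, the surface $B$ extends to an embedded annulus $\overline B$ with one boundary circle on $\partial W$. The manifold $W'$ is $W$ cut along $\overline B$ and reglued by $T$.

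On $\overline B$, the identity is isotopic to $T$ by an isotopy that fixes the upper boundary of $A$ and rotates the other circles backward. Inserting this isotopy in a thin collar of $\overline B$ gives a homeomorphism $\Psi:W'\to W$.

Under $\Psi$, a generic orbit of $Tf$ becomes a concatenation of orbit segments of $f$, backward arcs in $A$, and loops homotopic to the backward core of $A$. By Step 3, the arcs and loops contribute nonnegatively to $\Omega$. Hence $\Omega'=\Psi^*\Omega$ restricts to a positive class for the suspension of $Tf$.

Theorem~\ref{cone} now gives $f_\Omega\sim f$ and $f'_{\Omega'}\sim f'$. Both classes vanish on the $s_i$, and each $s_i$ meets the degeneracy curve once. By (\ref{count}), the corresponding marked points are two-pronged in both maps. After unmarking them we have pseudo-Anosov monodromies of the fibered manifolds $(W,\Omega)$ and $(W',\Omega')$. These are identified by $\Psi$, so the two maps are conjugate. \qed

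\section{Loops in Strata}\label{sec5}

Fix a genus and a list of cone angles that includes a pole. Let $\cQ$ be a connected component of the corresponding \textbf{stratum}, the orbifold of all flat surfaces with these data. A loop at $Y$ is a path of flat structures from $Y$ to some $Y_1$, together with an isomorphism $Y_1\to Y$. It permutes the marked points and their prongs.

A surface is \textbf{rational} if its periods are rational. Such surfaces are dense. Each is a union of horizontal cylinders with rational moduli, and likewise of vertical ones. Shearing a cylinder until one Dehn twist is completed gives a \textbf{shear loop}. Let $\Gamma$ be the quotient of $\pi_1(\cQ)$ by the normal subgroup generated by the shear loops of horizontal cylinders in rational surfaces.

\begin{proposition}\label{loops}
One can assign to each $\gamma\in\Gamma$ an almost equivalence class $[\gamma]$, depending only on the conjugacy class of $\gamma$, so that:
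\begin{enumerate}
\item $[\gamma]$ contains a pseudo-Anosov map of a surface in $\cQ$ that acts on prongs as $\gamma$ does;
\item every pseudo-Anosov map of a surface in $\cQ$ belongs to $[\gamma]$ for some $\gamma$ with the same action on prongs;
\item $[\gamma]$ is unchanged by forgetting a two-pronged marked point fixed by $\gamma$.
\end{enumerate}
\end{proposition}

\subsection{From Paths to Positive Maps}

Consider the category whose objects are the rational surfaces of $\cQ$ and whose morphisms are the positive maps. Two maps are identified if they are isotopic and act in the same way on sectors. The twist $(x,y)\mapsto(x+\kappa y,y)$, $\kappa>0$, in a horizontal cylinder is positive. So is the twist $(x,y)\mapsto(x,y+\kappa x)$ in a vertical one. Let $\mathcal G$ be the quotient category in which all these twists are declared to be identities. We write $\equiv$ for equality in $\mathcal G$.

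Nearby flat surfaces have a common triangulation by saddle connections. We call the resulting simplicial map, possibly followed by a linear change of the flat structure, the \textbf{natural map}.

\begin{lemma}\label{functor}
Homotopy classes of paths in $\cQ$ with rational endpoints determine invertible morphisms $\Phi(\gamma)$ of $\mathcal G$, compatibly with concatenation and with the action on prongs. If $\gamma$ is a short path whose natural map is positive, then $\Phi(\gamma)$ is that map.
\end{lemma}
\begin{proof}
For a rational $Y$, some power of $L=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ is the derivative of a product of twists in the horizontal cylinders. So the natural map $Y\to LY$ is invertible in $\mathcal G$. The same holds for the transpose of $L$, and hence for $J=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

Since $J$ has positive entries, each flat structure has a neighborhood on which all natural maps $Y\to JY'$ and $JY\to J^2Y'$ are positive. For rational $Y,Y'$ in it, put
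$$\Phi(Y,Y')=(Y'\to JY')^{-1}(Y\to JY')=(Y'\to J^2Y')^{-1}(Y\to J^2Y').$$
Factoring $Y'\to J^2Y''$ through $JY'$ gives
$$\Phi(Y',Y'')\Phi(Y,Y')=(Y''\to J^2Y'')^{-1}(JY'\to J^2Y'')(Y\to JY')=\Phi(Y,Y'').$$
Also $\Phi(Y,Y)=1$, and the definition commutes with isomorphisms. Subdividing paths and homotopies extends this local cocycle to the required $\Phi$. The last assertion is immediate from the formula.
\end{proof}

A shear loop can be divided into short positive steps. So $\Phi$ sends it to the twist, which is trivial in $\mathcal G$. Hence $\Phi$ is defined on $\Gamma$.

\subsection{From Positive Maps to Flows}

\begin{definition}
A \textbf{pinch} is a positive map $P:Y\to Y'$ with a factorization into positive maps $P':Y\to Y_*$ and $P'':Y_*\to Y'$, and a horizontal cylinder in $Y_*$ whose dual form $\omega$ satisfies
$$P'^*\omega\in K^+(Y),\qquad-P''_*\omega\in K^-(Y').$$
Here $\omega$ is $dy$ divided by the height on the cylinder, and zero elsewhere. The surface $Y_*$ need not be rational. We put $P_n=P''T^nP'$, where $T$ is the twist in the cylinder.
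\end{definition}

Every linear map with positive entries is a pinch. To see this, factor it as a product of two such maps. The horizontal direction of $Y_*$ can then be any direction in an open interval. This interval contains a uniquely ergodic direction \cite{KMS}, which is a limit of directions of cylinders \cite{Ma}. The classes $\omega$ of these cylinders converge projectively to the linear form of the limit direction, and that form satisfies the two open conditions.

The pinch persists when $Y$ and $Y'$ are slightly perturbed. So in $\cQ$ there are pinches between nearby rational surfaces, and by Lemma~\ref{functor} they are invertible in $\mathcal G$.

\begin{lemma}\label{pinch}
Let $P:Y\to Y'$ be a pinch, and let $F_1:Y'\to Y_1$ and $F_2:Y_1\to Y$ be positive. For large $n$, the map $G_n=F_1P_nF_2$ is isotopic to a pseudo-Anosov map. Its dilatation tends to infinity, and its flat structure, suitably normalized, converges to $[\xi,\eta]$, where
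$$\xi=-(F_1P'')_*\omega\in K^-(Y_1),\qquad\eta=(P'F_2)^*\omega\in K^+(Y_1).$$
If $D$ is the twist in a horizontal or vertical cylinder of $Y_1$, there is $n_0$ such that $D^jG_n\sim G_n$ for all $n\geq n_0$ and all $j\geq0$.
\end{lemma}
\begin{proof}
Let $c$ be the core of the cylinder of the pinch. We have
$$G_n^*\theta=G_0^*\theta+n\,\big((F_1P'')^*\theta\big)(c)\;\eta.$$
The coefficient of $n\eta$ is positive for $\theta=\eta$, because classes in $K^+(Y_*)$ are positive on $c$. So $G_n^*/n$ tends to an operator of rank one with eigenvector $\eta$ and positive eigenvalue. Thus $G_n^*$ has an eigenvector tending to $\eta$, with eigenvalue tending to infinity. The same argument applies to $G_{n*}$ and $\xi$. Lemma~\ref{criterion} gives the first two assertions.

We can represent these eigenvectors by forms on a fixed triangulation, converging to forms in the two cones. A horizontal core of $Y_1$ is then an increasing polygon whose slopes stay in a compact subset of $(0,\infty)$. So Proposition~\ref{twist} applies for large $n$. A vertical core is the mirror case.
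\end{proof}

\begin{proof}[Proof of Proposition~\ref{loops}]
Choose an invertible pinch $P$, conjugate $\gamma$ to its source, and write $\Phi(\gamma)\equiv FP$ with $F$ positive. We define $[\gamma]$ to be the class of $FP_n$ for large $n$.

Two choices of $F$ differ by finitely many insertions and deletions of twists. By Lemma~\ref{pinch}, they give the same class for each large $n$. Now let $\widetilde P$ be any invertible pinch, possibly equal to $P$. By invertibility we may take $F=F_2\widetilde PF_1$. Lemma~\ref{pinch}, applied first to $P$ and then to $\widetilde P$, gives for all large $n$ and $n'$
$$F_2\widetilde PF_1P_n\ \sim\ F_2\widetilde P_{n'}F_1P_n\ \sim\ F_2\widetilde P_{n'}F_1P.$$
The last map is conjugate to one that defines $[\gamma]$ by means of $\widetilde P$. So $[\gamma]$ is independent of $n$, of the pinch and of the conjugation. Property (1) follows from Lemma~\ref{criterion}. Property (3) holds because forgetting the point preserves positive maps, twists, natural maps and pinches.

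For (2), let $f$ be pseudo-Anosov and put
$$Y_t=[\,e^tdy+e^{-t}dx,\ e^tdy-e^{-t}dx\,],\qquad0\leq t\leq\log\lambda.$$
The map $f$ closes this path to a loop $\gamma$. The natural maps $Y_t\to Y_{t'}$, for $t<t'$, are linear with positive entries. Divide the path into short steps, make the first step a pinch, and perturb the division points to rational surfaces. The composite of the steps represents $\Phi(\gamma)$ and is isotopic to $f$. The pinched map is isotopic to $fT_c^n$, where $c$ is a closed geodesic of positive slope in the flat structure of $f$. By Proposition~\ref{twist}, $f\in[\gamma]$.
\end{proof}

\subsection{Bigons and Half Twists}

A horizontal saddle connection ending at a pole appears twice in succession on the boundary of the adjacent cylinder. We call this doubled segment a \textbf{folded edge}.

\begin{definition}
A \textbf{cap} of size $r\geq2$ at a marked point $z$ of a rational surface is a subsurface $S$ bounded by a single horizontal saddle connection $s$ from $z$ to $z$. We require that $S$ have angle $(r-1)\pi$ at $z$ and that its other marked points be poles. A cap of size $1$ is a horizontal saddle connection from $z$ to a pole; in this case $s$ is the folded edge.
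\end{definition}

\begin{lemma}\label{cap}
Let $Y$ have a cap $S$ of size $r$ at $z$. Let $\gamma$ be a loop at $Y$ for which $z$ has type $(m,r)$. Then $[\gamma]$ contains a map, acting on prongs as $\gamma$ does, with a bigon at $z$ that is the union of $S$ and a triangle.
\end{lemma}
\begin{proof}
Write $\Phi(\gamma)\equiv F_1PF_2$. Let $D$ be the product of the twists in all horizontal cylinders of $Y$, with cores $c_i$ and dual forms $\omega_i$. For each $N$, the class $[\gamma]$ is represented by
\begin{equation}\label{wide}
f=D^NF_1P_nF_2D^N,\qquad n\text{ large}.
\end{equation}
By Lemma~\ref{pinch}, the flat structure of $f$ tends to
$$\Big[\,\xi-N\sum_i\xi(c_i)\omega_i,\ \ \eta+N\sum_i\eta(c_i)\omega_i\,\Big],$$
where $\xi$ and $\eta$ do not depend on $N$.

In this structure each horizontal cylinder of $Y$ develops onto the region between two periodic increasing curves. The shapes of these curves are independent of $N$, and their distance grows linearly with $N$. For large $N$, the horizontal saddle connections of $Y$ therefore span rectangles with disjoint interiors, and we can straighten them to the diagonals. So each cylinder becomes a very wide annulus bounded by two increasing chains of saddle connections. This condition is open, so it holds in the flat structure of $f$ for large $n$. We may also assume $\lambda\geq2$.

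Develop $s$ as the segment from $(0,0)$ to $(w,h)$, with $w,h>0$ and with $S$ on its left. Put
$$u=\Big(\frac{\lambda w}{\lambda-1},\ \frac{-h}{\lambda-1}\Big),\qquad\text{so that}\qquad\mathrm{diag}(\lambda^{-1},\lambda)\,u=u-(w,h).$$
The triangle with base $s$ and apex $u$ lies in the half-strip $s+\mathbb R_{\geq0}u$. Since $u$ has negative slope, such half-strips over different edges of an increasing chain do not overlap. Hence the triangle embeds in the annulus on the right of $s$, except that its two base vertices are identified.

Let $e$ and $e'$ be its sides from $(0,0)$ and from $(w,h)$. The quadrant of $e'$ at $z$ is $r$ half turns counterclockwise from that of $e$. Together with the formula for $u$, this gives $f(e)=e'$. At $u$ the two sides lie in one quadrant. So $S$ and the triangle form a bigon.
\end{proof}

If a horizontal saddle connection joins two poles, shearing the adjacent cylinder by half its circumference gives a loop $\sigma$. We call $\sigma$ and its conjugates \textbf{half twists}. We have $\sigma^2=1$ in $\Gamma$, and $\Phi(\sigma)$ is the half twist of the two poles.

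\begin{corollary}\label{half}
If $\gamma$ or $\gamma\sigma$ fixes one of the two poles exchanged by a half twist $\sigma$, then $[\gamma\sigma]=[\gamma]$.
\end{corollary}
\begin{proof}
Since $\sigma^2=1$, we may assume that $\gamma$ fixes the pole. After a conjugation, $\sigma$ comes from a cap of size $1$ at the base point. Take $f$ as in (\ref{wide}), with $N>|j|$ for the integer $j$ of Lemma~\ref{bigon}(2). By that lemma $f\sim f\sigma^j$. The map $D^N\sigma^j$ is positive and equals $\Phi(\sigma)$ in $\mathcal G$. So $f\sigma^j$ represents $[\gamma\sigma]$ for large $n$.
\end{proof}

\section{Strata with Many Poles}\label{sec6}

Let $z_1,\dots,z_t$ be the marked points other than the poles, with $m_1,\dots,m_t$ prongs. We call the stratum \textbf{large} if $g\geq2$ and, for some ordering, $m_1\geq6g+t$. By (\ref{GB}), the number $n$ of poles then satisfies
\begin{equation}\label{poles}
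n-t\geq2g+2.
\end{equation}

\subsection{Some Explicit Surfaces}

\begin{lemma}\label{models}
A large stratum contains rational surfaces with each of the following:
\begin{enumerate}
\item a nonseparating horizontal cylinder, a horizontal saddle connection between two poles, and a cap of size $1$ at $z_1$;
\item a cap of genus zero and size $r$ at $z_i$, for any given $i\geq2$ and $1\leq r\leq m_i$;
\item a cap of genus one and size $5$ at $z_i$, for any given $i\geq2$ with $m_i\geq5$.
\end{enumerate}
\end{lemma}
\begin{proof}
We build a ribbon graph. At $z_1$, attach $2g-2$ loops forming a graph of genus $g-1$ with one face, and two more loops that bound monogons. Join $z_1$ by an edge to each other $z_i$. Then add edges ending at poles until each $z_i$ has valence $m_i$. Connect the two monogons by a cylinder. Attach a cylinder $C$ to the remaining face, and fold its free boundary onto an edge between two poles. With rational lengths this proves (1).

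For (2), leave $z_i$ out of the graph. Divide the free boundary of $C$ into a segment $s$ and $m_i-r$ folded edges, all based at $z_i$. If $r=1$, fold $s$ as well. If $r\geq2$, glue along $s$ a cylinder with one boundary made of $s$ and $r-2$ folded edges, and fold its other boundary.

For (3), use the graph for genus $g-1$ and divide the boundary of $C$ as before, with $r=5$. Glue along $s$ a cylinder with one boundary made of $s$ and an edge $b$, and the other made of $b$ and a folded edge. This cylinder becomes a one-holed torus with one pole and with angle $4\pi$ at $z_i$.
\end{proof}

\subsection{The Fundamental Group}

Let $\cQ^+$ be the cover of a large stratum in which the $z_i$ are labelled and a prong is chosen at each of them. The poles are not labelled. Linear systems were used by Salter \cite{Sa} to study strata of abelian differentials with many simple zeros. Here we apply them to the reciprocal of a quadratic differential.

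\begin{lemma}\label{pi1}
The space $\cQ^+$ is connected. Its fundamental group is normally generated by one shear loop and one half twist, and it acts doubly transitively on the poles.
\end{lemma}
\begin{proof}
A flat surface is a Riemann surface $C$ with a quadratic differential $q$. A prong at $z_i$ corresponds to a tangent vector $v_i$ such that $q=w^{m_i-2}(1+O(w))\,dw^2$ in coordinates with $dw(v_i)=1$. Let $\mathcal M$ be the moduli space of the data $(C,z_i,v_i)$. It is a connected manifold, and its fundamental group is the mapping class group of a surface of genus $g$ with $t$ boundary circles. Since $g\geq2$, this group is normally generated by one nonseparating Dehn twist \cite[Chapter 4]{FM}.

The reciprocal $1/q$ is a holomorphic section of the line bundle $K_C^{-2}(\sum(m_i-2)z_i)$, of degree $n$. It has prescribed nonzero values at the $z_i$, and its zeros are the poles. Let $E\to\mathcal M$ be the space of all sections with these values. By (\ref{poles}) and Riemann--Roch, $E$ is a bundle of affine spaces. The same is true after imposing vanishing on any divisor of degree two away from the $z_i$. Thus $\pi_1(E)=\pi_1(\mathcal M)$, and
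$$\cQ^+=E-\Delta,$$
where $\Delta$ is the set of sections with a multiple zero.

The pairs consisting of a section and a multiple zero of it form an affine bundle over a connected base. So $\Delta$ is an irreducible hypersurface. It follows that $\cQ^+$ is connected, and that the kernel of $\pi_1(\cQ^+)\to\pi_1(E)$ is normally generated by a single meridian of $\Delta$. In the same way, the space of points of $\cQ^+$ with two chosen poles is connected. This gives the double transitivity.

On the surface of Lemma~\ref{models}(1), the shear loop of the nonseparating cylinder maps to a normal generator of $\pi_1(E)$. It remains to show that its half twist is a meridian.

On the cylinder adjacent to the two poles, take a coordinate $\zeta$ in which $q$ is a constant multiple of $d\zeta^2/\zeta^2$. Cut off the folded end and glue in a disk with coordinate $w=\zeta+\epsilon/\zeta$. Since
$$\frac{d\zeta^2}{\zeta^2}=\frac{dw^2}{w^2-4\epsilon},$$
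this is a holomorphic disk in $E$ on which $1/q$ has zeros at $\pm2\sqrt\epsilon$. So it meets $\Delta$ transversally, at a smooth point, when $\epsilon=0$. For $\epsilon\neq0$ the new surface is the old one with the cylinder lengthened and folded by $\zeta\mapsto\epsilon/\zeta$. One turn of $\epsilon$ about $0$ rotates the fold by half a turn.
\end{proof}

\subsection{Types}

Suppose that a pseudo-Anosov map fixes all marked points other than the poles. Its \textbf{type} is the list $\tau=(g;(m_1,r_1),\dots,(m_t,r_t))$ of the genus and the types of those points. We call $\tau$ large if its stratum is large.

\begin{proposition}\label{unique}
For each large type $\tau$ there are pseudo-Anosov maps of type $\tau$, and they all lie in one almost equivalence class $C(\tau)$.
\end{proposition}
\begin{proof}
Since $\cQ^+$ is connected, every type is realized by a loop. Existence then follows from Proposition~\ref{loops}(1).

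Let two maps of type $\tau$ belong to $[\gamma]$ and $[\gamma']$, as in Proposition~\ref{loops}(2). Conjugating by a suitable path, we may assume that $\gamma$ and $\gamma'$ have the same base point and that $\gamma^{-1}\gamma'$ lifts to a loop in $\cQ^+$. By Lemma~\ref{pi1}, $\gamma'\in\gamma H$, where $H$ is the normal subgroup of $\Gamma$ generated by the half twists. The same lemma shows that every transposition of poles is induced by a half twist.

If $\gamma$ moves a pole $p$, choose a half twist $\sigma$ exchanging $p$ and $\gamma^{-1}(p)$. Then $\gamma\sigma$ fixes $p$ and all poles fixed by $\gamma$, and $[\gamma\sigma]=[\gamma]$ by Corollary~\ref{half}. So we may assume that $\gamma$ and $\gamma'$ fix every pole.

Let $H_0$ be generated by the products $\sigma\sigma'$ of two half twists that induce the same transposition. It is normal in $H$. The group $H/H_0$ is generated by involutions indexed by the transpositions, and they conjugate one another as transpositions do. They therefore satisfy the Coxeter relations of the symmetric group $S_n$. So $H/H_0\to S_n$ is an isomorphism, and $\gamma'\in\gamma H_0$.

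Finally, if $\gamma$ fixes every pole, then so does $\gamma\sigma\sigma'$. Two applications of Corollary~\ref{half} give $[\gamma]=[\gamma\sigma]=[\gamma\sigma\sigma']$.
\end{proof}

\begin{proposition}\label{moves}
The class $C(\tau)$ is unchanged by the following operations, provided that the types before and after are large:
\begin{enumerate}
\item adding an entry $(2,0)$ or $(2,1)$;
\item replacing a first entry $(m_1,1)$ by $(m_1+1,1)$;
\item replacing another entry $(m,\pm r)$ by $(m+r,\pm r)$, where $1\leq r\leq m$;
\item replacing an entry $(6,5)$ by $(11,5)$, and $g$ by $g+1$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), unmark the point in a map of the new type. For the others, Lemma~\ref{models} provides a cap, of genus one in case (4) and of genus zero otherwise. Base a loop of type $\tau$ at that surface. Lemma~\ref{cap} gives a map in $C(\tau)$ with a bigon, and Lemma~\ref{bigon}(1) with $N=1$ gives an almost equivalent map of the new type. The negative sign in (3) is the mirror case.
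\end{proof}

\section{Necessary and Sufficient Conditions for Almost Equivalence}\label{sec7}

\textbf{Proof of the necessity of the condition in Theorem~\ref{main}(1).}
Let $U$ be a small closed neighborhood of a periodic orbit $\gamma$. The points of $U-\gamma$ whose forward orbits stay in $U$ lie on the local stable manifold, and they form $k(\gamma)$ components that accumulate on $\gamma$. So $k(\gamma)$ is determined by the oriented orbits in a punctured neighborhood of $\gamma$. An almost equivalence matches the ends of the two complements, and it matches the periodic orbits that were not removed. Hence it preserves $\cK$. \qed

\medskip
\noindent\textbf{Proof of the sufficiency of the condition in Theorem~\ref{main}(1).}
By Theorem~\ref{birkhoff}, it is enough to show that the class of a twisted pseudo-Anosov map $f$ is determined by its list $\cK=\{k_1,\dots,k_l\}$. By Lemma~\ref{normal} we may assume that $g\geq2$, that there is a pole, and that all marked points other than the poles are fixed.

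We first create many poles. Write $f\in[\gamma]$, with $\gamma$ based at a rational surface. Mark the midpoint $z$ of the horizontal saddle connection issuing from a pole. Lift $\gamma$ to a loop that fixes $z$. Composing if necessary with a turn of $z$ about the pole, we may assume that $z$ has type $(2,1)$. By Proposition~\ref{loops}(3) the class has not changed. There is a cap of size $1$ at $z$. So Lemmas~\ref{cap} and~\ref{bigon} give an almost equivalent map of the same genus in which $z$ has type $(2+N,1)$.

Thus $f\in C(\tau)$ for a large type with first entry $(m_1,1)$. By Proposition~\ref{moves}(2), the value of $m_1$ does not matter. We take it large enough for all the steps below.

Next we apply the Euclidean algorithm. Any other entry with $m\geq3$ and nonzero rotation can be written $(m,\pm r)$ with $1\leq r\leq m/2$. Operation (3) replaces it by $(m-r,\pm r)$, which has the same $k$. Repeating, we reach $(k,0)$ with $k\geq3$, or else $(2,0)$ or $(2,1)$, which we delete. Hence $f$ lies in
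$$C_g=C\big(g;(m_1,1),(k_1,0),\dots,(k_l,0)\big).$$

Finally, the same algorithm lets us add or delete any entry with $k=1$. Add $(6,5)$, apply operation (4), and delete $(11,5)$. This shows that $C_g=C_{g+1}$ for all $g\geq2$. So the class of $f$ depends only on $\cK$. \qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{main}(2).}
Take a planar tree with unit edges whose vertices other than the leaves have valences $k_1,\dots,k_l$. If $l=0$, take a single edge. Attach a cylinder of height one along the tree and fold its other boundary. This is a rational flat sphere.

For a suitable $N$, products of horizontal and of vertical twists have derivatives $\left(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$. After a linear change of the flat structure, their composite is a pseudo-Anosov map that fixes every prong. It is twisted, since it has poles, and its list is $\cK$. By the preceding proof, its suspension on $\Sph$ is almost equivalent to the given flow. \qed

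\medskip
\noindent\textbf{Proof of Corollary~\ref{cor}.}
An almost equivalence with a suspension carries the fiber to a Birkhoff section of the same genus; see \cite[Section 2]{Ts2}. An Anosov flow has $\cK=\emptyset$, and the suspension in (1) is twisted. So Theorem~\ref{main} gives (1) and one implication of (2). Conversely, by (\ref{GB}) the return map to a section of genus zero has a pole, so the flow is twisted. \qed

\end{document}
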